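\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\bU}{\mathbf U}
\newcommand{\bF}{\mathbf F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\pa}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title{\bf Zigzag instability of vortex pairs\\ in strongly stratified fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

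\begin{document}
\maketitle

\begin{abstract}
A pair of vertical vortices in a strongly stratified fluid bends sideways and breaks into horizontal layers, as Billant and Chomaz discovered in 2000. We prove this ``zigzag'' instability for the linearized three-dimensional Euler--Boussinesq equations, with no hydrostatic approximation. If the buoyancy frequency $N$ is large, the Lamb--Chaplygin dipole has a simple unstable eigenvalue at every vertical wavenumber $k$ in a range $k_0\le k\le\mu_0N$, and we determine its leading term. This follows from a criterion for nondegenerate travelling and rotating vortices, which also gives the instability of well separated counter-rotating and co-rotating pairs. As in the Benjamin--Feir problem, the eigenvalue comes from a Jordan block produced by symmetries. We separate this block from the internal waves by estimates that are uniform in $N$.
\end{abstract}

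\tableofcontents

\section{Introduction}

A stable stratification inhibits vertical motion, so one might expect a tall columnar flow in a strongly stratified fluid to remain two-dimensional. In 2000 Billant and Chomaz \cite{BC1} observed the opposite. A vertical vortex pair is twisted, displaced sideways and finally sliced into thin layers. They called this the \emph{zigzag instability}, and studied it for the Lamb--Chaplygin dipole by a formal multiple-scale expansion \cite{BC2} and numerically \cite{BC3}. It was later found for co-rotating vortices \cite{OCB,OBC}, and a formal theory for well separated vortices is given in \cite{Bi}. It is regarded as a basic route to the layers seen in stratified turbulence \cite{DBC,WS}. To our knowledge it has not been proved for any vortex pair.

In mathematical terms the question is the following. A steadily travelling or rotating solution of the planar Euler equations also solves the Euler--Boussinesq equations \eqref{Bou}, for any buoyancy frequency $N$. Its linear perturbations proportional to $e^{ikz}$ obey an equation $\pa_t\bU=\cL_{k,N}\bU$ on $\R^2$, see \eqref{lin}. One has to show that $\cL_{k,N}$ has an eigenvalue with positive real part, whose eigenvector is close to a rigid displacement of the vortex.

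Our general result is Theorem \ref{main}. We begin with the flow considered in \cite{BC2,BC3}, the Lamb--Chaplygin dipole of unit radius and speed. If $j$ is the first positive zero of the Bessel function $J_1$, its stream function in the moving frame and its pressure are
\begin{equation}\label{Lamb}
\Psi=\begin{cases}-\dfrac{2J_1(jr)}{jJ_0(j)}\sin\theta,&r\le1,\\[2mm]-(r-r^{-1})\sin\theta,&r\ge1,\end{cases}
\qquad P=\tfrac12\big(1-|\nabla\Psi|^2-j^2\Psi^2\mathbf 1_{r<1}\big).
\end{equation}

\begin{teo}\label{thm:Lamb}
For every $k_0>0$ there is $\mu_0>0$ such that, whenever $k_0\le k\le\mu_0N$, the operator $\cL_{k,N}$ of the Lamb--Chaplygin dipole has a positive, algebraically simple eigenvalue
\begin{equation}\label{rate}
\lambda=\frac kN\big(\sigma_*+o(1)\big),\qquad \sigma_*^2=\frac1{2\pi}\int_{\R^2}|\pa_2P|^2\,dx>0 .
\end{equation}
Here $o(1)\to0$ as $k/N\to0$, uniformly in $k\ge k_0$. In this limit the suitably normalized eigenvector converges in $L^2$ to the infinitesimal translation of the dipole perpendicular to its direction of travel.
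\end{teo}

Several remarks are in order.

1. In a tank of height $H$ the admissible wavenumbers are the multiples of $\pi/H$. Hence the dipole is unstable for \emph{all} large $N$, with at least a constant times $N$ unstable modes. Those with $k$ comparable to $\mu_0N$ have vertical scale of order $1/N$ and a growth rate bounded below independently of $N$. This is the scaling predicted in \cite{BC2,BC3}.

2. A quadrature, not used in the proofs, gives $\sigma_*^2\approx3.7$. The formal expansion of \cite{BC2} gives $3.67$.

3. The eigenvalue \eqref{rate} is the only one with $N\lambda/k$ in a given compact subset of the open right half-plane. In particular no mirror-symmetric mode grows at this scale, whereas the classical instability of Crow \cite{Cr} in a homogeneous fluid is mirror-symmetric.

4. We also prove the instability of well separated counter-rotating and co-rotating pairs (Proposition \ref{examples}). For travelling pairs, Theorem \ref{fixedN} gives the long-wave growth rate at almost every fixed $N$, large or not.

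5. Our results are linear and inviscid. We do not determine the most unstable value of $k/N$.

\smallskip

Our starting point is the treatment of the Benjamin--Feir instability by Berti, Maspero and Ventura \cite{BMV}. There the symmetries of a travelling wave create a defective eigenvalue zero, which a long-wave parameter unfolds. The problem is reduced to a small matrix, exact knowledge of the generalized kernel removes the terms that could spoil the decisive sign, and the unstable block is decoupled from faster waves. We follow this plan with $\mu=k/N$ in place of the Floquet exponent. The insight that translation and rotation invariance are behind the zigzag instability is due to \cite{BC2}.

Two obstacles prevent us from using Kato's projectors as in \cite{BMV}. First, zero is embedded in the essential spectrum of the planar problem. Second, the perturbation is singular: $k$ and $N$ are unbounded, and internal waves resonate with the motion of the fluid along its streamlines. We replace the projector by a bordered (Grushin) problem, cf.\ \cite{SZ}. The planar part is handled with an operator introduced by Lin \cite{Lin}. The main new point is an estimate which shows that the internal waves carry a vanishing fraction of the energy, without locating their resonances.

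Concerning related rigorous work, the Lamb--Chaplygin dipole is orbitally stable in the plane within a symmetry and sign class \cite{AC}, and its planar dynamics is studied further in \cite{LSZ,NV}. For single columnar vortices in a homogeneous fluid see \cite{GS,AO}, and for the instability of planar Taylor--Green vortices see \cite{CCDV}. Unstable manifolds for stratified Euler equations are the subject of \cite{LWZ}.

\section{The zigzag spectrum of a vortex pair}\label{sec:2}

We write $x=(x_1,x_2)$ for the horizontal variable, $J(a_1,a_2)=(a_2,-a_1)$, and $\curl u=\pa_1u_2-\pa_2u_1$. The convolution with $-\frac1{2\pi}\log|x|$ is denoted by $G$. The norm of $L^2(\R^2)$ is $\|\cdot\|$, the pairing $\la f,g\ra=\int f\cdot g$ is bilinear, and $(f,g)=\la f,\bar g\ra$.

\medskip\noindent{\bf The Boussinesq equations and the vortex pairs.}
The velocity $\mathbf v$ and the normalized buoyancy $b$ satisfy
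\begin{equation}\label{Bou}
\pa_t\mathbf v+\mathbf v\cdot\nabla\mathbf v+\nabla p=Nb\,e_z,\qquad \pa_tb+\mathbf v\cdot\nabla b+N\mathbf v\cdot e_z=0,\qquad\dv\mathbf v=0 .
\end{equation}
Every planar Euler flow is a solution with $b=0$.

\begin{defn}
A \emph{vortex pair} of speed $c\in\R$ is a real, compactly supported Lipschitz function $\Omega\ne0$ of one of the following two types, where $\psi=G\Omega$:
\begin{itemize}
\item[(T)] \emph{travelling}: $\iota x=(x_1,-x_2)$, $\ \Omega\circ\iota=-\Omega$, $\ \Psi=\psi-cx_2$, $\ \varpi=0$;
\item[(R)] \emph{rotating}: $\iota x=-x$, $\ \Omega\circ\iota=\Omega$, $\ \Psi=\psi+\frac c2|x|^2$, $\ \varpi=c$.
\end{itemize}
We require that $\nabla\Omega=h\nabla\Psi$, where $h=h\circ\iota$ is real and bounded, vanishes outside the core $\cC=\{\Omega\neq0\}$, and is invariant under the flow of $U=J\nabla\Psi$. In case (R) we also require that the pressure $P$ below is not radial.
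\end{defn}

When $\Omega$ is a function of $\Psi$ on each component of $\cC$, $h$ is the derivative of that function. Put $V=J\nabla\psi$ and $D=U\cdot\nabla$. The field $U$ is $C^1$, globally Lipschitz and divergence free, so $D$ is skew-adjoint on $L^2(\R^2)$. It commutes with multiplication by $\Omega$, $h$ and $\mathbf 1_\cC$. The Euler equation in the moving frame is
\begin{equation}\label{steady}
DV-\varpi JV+\nabla P=0 .
\end{equation}
Outside a disc, $P=(V-U)\cdot V-\frac12|V|^2$ up to a constant, which we choose so that $P\to0$ at infinity.

\medskip\noindent{\bf Linearization at a vortex pair.}
Let $k>0$, and let $u,w$ be the horizontal and vertical velocities of a perturbation proportional to $e^{ikz}$. With $\cE u=Du+u\cdot\nabla V-\varpi Ju$, the linearized equations in the moving frame are
\begin{equation}\label{lin}
\pa_tu+\cE u+\nabla p=0,\quad(\pa_t+D)w+ikp=Nb,\quad(\pa_t+D)b+Nw=0,\quad\dv u+ikw=0 .
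\end{equation}
We denote by $\cL_{k,N}$ their generator (see Lemma \ref{fred}) on
\[
\cH=\{\bU=(u,w,b)\in L^2(\R^2;\C^4):\ \dv u+ikw=0,\ \curl u\in L^2\}.
\]
It commutes with the involution $(u,w,b)\mapsto(\iota u\circ\iota,w\circ\iota,b\circ\iota)$.

\medskip\noindent{\bf The eigenvalue zero of the planar problem.}
A \emph{direction} is one of the rigid motions $X=J\nabla\chi$ given by
\[
\text{(T)}\quad X=e_2,\ \chi=-x_1\quad\text{or}\quad X=e_1,\ \chi=x_2;\qquad\qquad\text{(R)}\quad X=-Jx,\ \chi=-\tfrac12|x|^2 .
\]
We associate with it
\[
\zeta_0=X\cdot\nabla\Omega,\quad\varphi_0=G\zeta_0=X\cdot\nabla\psi,\quad u_0=J\nabla\varphi_0,\quad p_0=X\cdot\nabla P,\quad a=X\cdot V-\lim_{|x|\to\infty}X\cdot V .
\]
Let $\cH_X$ be the eigenspace of the involution which contains $(u_0,0,0)$. In case (T), $\cH=\cH_{e_1}\oplus\cH_{e_2}$. We have
\begin{equation}\label{ident}
\cE u_0+\nabla p_0=0,\qquad Da=-p_0,\qquad u_0=\nabla a+\Omega\nabla\chi .
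\end{equation}
The first identity is the derivative of \eqref{steady} along the flow of $X$. The second follows by multiplying \eqref{steady} by $X$. The third is Cartan's formula for the Lie derivative of $V$.

We have $\psi\in W^{3,q}_{\rm loc}$ for all $q<\infty$, and $\psi$ is harmonic outside a disc. Its multipole expansion has no logarithm in case (T) and only even harmonics in case (R). Therefore, as $|x|\to\infty$,
\begin{equation}\label{decay}
P,\ DP,\ a,\ \varphi_0,\ p_0,\ Dp_0=O(|x|^{-2}),\qquad u_0,\ Du_0=O(|x|^{-3}),\qquad\nabla V=O(|x|^{-n_*}),
\end{equation}
with $n_*=3$ in case (T) and $n_*=2$ in case (R). All these functions are in $L^2$.

Moreover $p_0\ne0$ and $\zeta_0\ne0$. In case (R) this follows from the definition. In case (T), $\zeta_0\neq0$ because $\Omega$ has compact support. If $p_0=0$ then $P=0$, so the particles move with constant velocity. Then $U=0$ on the bounded invariant set $\cC$, which is impossible.

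Let $\Pi$ be the orthogonal projector of $L^2(\cC)$ onto $\ker D$. On a closed streamline it is the time average. Let $Z\subset L^2(\cC)$ be the space of functions with zero integral and the same $\iota$-parity as $\zeta_0$. On $Z$ we consider Lin's operator \cite{Lin} in the form
\[
T_0\zeta=\zeta-(1-\Pi)(hG\zeta).
\]
It is a compact perturbation of the identity, and $\la T_0\zeta,G\zeta'\ra$ is symmetric in $\zeta,\zeta'$. Since
\begin{equation}\label{chi}
-D\chi=X\cdot\nabla\Psi=\varphi_0+\text{const},\qquad \zeta_0=hX\cdot\nabla\Psi=-D(h\chi),\qquad\la\chi,\zeta_0\ra=0,
\end{equation}
we have $T_0\zeta_0=0$.

\begin{defn}
The pair is \emph{nondegenerate} in the direction $X$ if $\ker T_0=\C\zeta_0$.
\end{defn}

In that case the range of $T_0$ is $\{\zeta\in Z:\la\zeta,\varphi_0\ra=0\}$. As $\la(1-\Pi)(h\chi),\varphi_0\ra=\la\chi,\zeta_0\ra=0$, there is a unique $\zeta_1\in Z$, necessarily real, with
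\begin{equation}\label{zeta1}
T_0\zeta_1=-(1-\Pi)(h\chi),\qquad\la\zeta_1,\zeta_0\ra=0 .
\end{equation}
We call $\fm=\la\chi,\zeta_1\ra$ the \emph{mass} in the direction $X$. It is the change of the impulse $\la\chi,\Omega\ra$ per unit change of speed along $X$, among rearrangements of $\Omega$. By \eqref{chi} it is unaffected by adding a multiple of $\zeta_0$ to $\zeta_1$.

In case (T), with $X=e_2$ and $c\ne0$, the mass is explicit. Indeed $\pa_\theta\Omega=h(G\pa_\theta\Omega+c\chi)$ and $\pa_\theta\Omega=D(h|x|^2/2)$. Thus $\zeta_1=-c^{-1}\pa_\theta\Omega$ modulo $\zeta_0$, and
\begin{equation}\label{massT}
\fm=c^{-1}\int_{\R^2}x_2\,\Omega\,dx .
\end{equation}

From now on $\mu=k/N$, and $\cK$ is an arbitrary compact subset of $\{\re\sigma>0\}$. Here is the general statement.

\begin{teo}[\bf Zigzag spectrum]\label{main}
Let a vortex pair be nondegenerate in the direction $X$, with mass $\fm$, and let $k_0>0$. There is $\mu_0>0$ such that the following holds for $k_0\le k\le\mu_0N$.
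\begin{itemize}
\item[(i)] If $\fm>0$, then $\cL_{k,N}|_{\cH_X}$ has a positive, algebraically simple eigenvalue
\[
\lambda=\mu\big(\fm^{-1/2}\|X\cdot\nabla P\|+o(1)\big),
\]
and no other eigenvalue in $\mu\cK$. It has an eigenvector equal to $(u_0,0,0)+o(1)$ in $L^2$. Both remainders tend to zero as $\mu\to0$, uniformly in $k\ge k_0$.
\item[(ii)] If $\fm\le0$, then $\cL_{k,N}|_{\cH_X}$ has no eigenvalue in $\mu\cK$.
\end{itemize}
\end{teo}

At fixed $N$ the resonances enter the leading term. Let $\nu$ be the spectral measure of $-iD$ associated with $p_0$, and set
\[
\Theta(N)=\mathrm{p.v.}\int_\R\frac{d\nu(s)}{N^2-s^2}.
\]

\begin{teo}[\bf Fixed stratification]\label{fixedN}
Let a travelling pair be nondegenerate in the direction $X$, with $\fm\ne0$. For almost every $N>0$ the number $\Theta(N)$ exists and the following holds as $k\to0^+$. If $\Theta(N)/\fm>0$, then $\cL_{k,N}|_{\cH_X}$ has a simple real eigenvalue $\lambda=k\big(\sqrt{\Theta(N)/\fm}+o(1)\big)$. Otherwise it has no eigenvalue in $k\cK$. Moreover $|N^2\Theta(N)-\|p_0\|^2|\le1/N$ for all $N$ outside a set of finite measure.
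\end{teo}

The hypotheses hold for the classical configurations.

\begin{prop}\label{examples}
(a) The Lamb--Chaplygin dipole is nondegenerate in both directions. Its mass is $2\pi$ for $X=e_2$ and is negative for $X=e_1$.

(b) Let $m\ge2$, and let $\Phi_0$ be the radial solution of $-\Delta\Phi_0=\omega_0:=(\Phi_0)_+^m$ in $\R^2$ which is positive exactly in the unit disc. For all large $d$ there are a travelling pair and a rotating pair, each made of two vortices near $\pm\frac d2e_2$ whose profiles tend to $\omega_0$, up to sign, as $d\to\infty$. They are nondegenerate in the directions $e_2$ and $-Jx$ respectively, with masses $2\pi d^2(1+o(1))$ and $\frac\pi4d^4(1+o(1))$.
\end{prop}

\noindent{\bf Strategy and outline of the proof.}
The functions $\zeta_0,\zeta_1$ form a Jordan chain of the planar problem. Bending the vortex column creates a vertical pressure gradient, which displaces the density surfaces. The resulting horizontal divergence is $\dv u=-(\lambda+D)\rho$, with $\rho\approx\mu^2p$, and it exerts a force on the vortex. This suggests that displacement and impulse evolve by the Hamiltonian matrix
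\[
\begin{pmatrix}0&\fm^{-1}\\ \mu^2\|p_0\|^2&0\end{pmatrix}.
\]
In Section \ref{sec:3} we introduce a scalar function $\gamma(\lambda)$ whose zeros are the eigenvalues. It has to be computed up to $o(\mu^2)$, but our estimates only give $\|\rho\|=o(\mu)$. The gap is closed by an exact impulse identity, proved in Section \ref{sec:4}, in which $\rho$ matters only through $\la p_0,\rho\ra$. In Section \ref{sec:5} we show that the energy of the remainder is bounded, then that it tends to zero, and we evaluate $\la p_0,\rho\ra$. Proposition \ref{examples} is proved in Appendix \ref{app}.

\section{Perturbative approach to the embedded eigenvalue}\label{sec:3}

For $\bU=(u,w,b)\in\cH$ we write
\[
\zeta=\curl u,\qquad\rho=-i\mu b,\qquad Q=\zeta-\Omega\rho .
\]
Thus $Q$ is the linearized potential vorticity. We give $\cH$ the Hilbert norm $(\|\bU\|^2+\|Q\|^2)^{1/2}$.

\begin{lem}\label{fred}
System \eqref{lin} defines a $C_0$ group on $\cH$. Its generator $\cL_{k,N}$ has domain $\{\bU\in\cH:D\bU,DQ\in L^2\}$ and is the sum of a skew-adjoint and a compact operator. In particular $\lambda-\cL_{k,N}$ is Fredholm of index zero on $\cH_X$ when $\re\lambda>0$.
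\end{lem}

\begin{proof}
We use the identities $\dv\cE u=D\dv u+2\dv(u\cdot\nabla V)$ and $\curl\cE u=D\zeta+\dv(\Omega u)$. Define
\[
p=(k^2-\Delta)^{-1}\big(2\dv(u\cdot\nabla V)-ikNb\big)\in H^1 .
\]
With this $p$, the first three equations of \eqref{lin} are a bounded perturbation of transport, so they define a group on $L^2$. The distribution $\dv u+ikw\in H^{-1}$ is transported by $U$, and therefore stays zero if it is zero initially. In that case
\begin{equation}\label{PV}
(\pa_t+D)Q=-u\cdot\nabla\Omega .
\end{equation}
Hence the group restricts to a $C_0$ group on $\cH$, with the stated domain. On this domain
\[
\re(\cL_{k,N}\bU,\bU)_\cH=-\re(u\cdot\nabla V,u)-\re(u\cdot\nabla\Omega,Q).
\]
The map $\bU\mapsto u$ is bounded from $\cH$ to $H^1$, and $\nabla V,\nabla\Omega$ are bounded and vanish at infinity. By Rellich's theorem the right-hand side is $(A\bU,\bU)_\cH$ with $A$ compact and self-adjoint. So $\cL_{k,N}-A$ generates a group of isometries, and it is skew-adjoint by Stone's theorem.
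\end{proof}

\noindent{\bf The bordered problem.}
Since $\zeta_0\neq0$, the function $X\cdot\nabla\Psi$ does not vanish identically on $\cC$. Fix a real $f\in C_c^\infty(\cC)$, with the parity of $\zeta_0$, such that
\begin{equation}\label{f}
\la f,X\cdot\nabla\Psi\ra=1 .
\end{equation}
Let $F=f\nabla\Psi$, so that $\curl F=Df$. Let $\bF\in\cH_X$ be the $L^2$ projection of $(F,0,0)$ on the fields with $\dv u+ikw=0$. For $\re\lambda>0$ the operator
\[
\mathcal P(\lambda)(\bU,\gamma)=\big((\lambda-\cL_{k,N})\bU-\gamma\bF,\ \la\zeta,\zeta_0\ra/\|\zeta_0\|^2\big)
\]
on $\cH_X\times\C$ is Fredholm of index zero. Set
\[
S=\lambda+D,\qquad S^t=\lambda-D,\qquad R=S^{-1}.
\]
A solution of $\mathcal P(\lambda)(\bU,\gamma)=(0,\alpha)$ satisfies, for some $p\in H^1$,
\begin{equation}\label{bord}
\begin{gathered}
\lambda u+\cE u+\nabla p=\gamma F,\qquad Sw+ikp=Nb,\qquad Sb+Nw=0,\\
\dv u=-ikw=-S\rho,\qquad\la\zeta-\alpha\zeta_0,\zeta_0\ra=0 .
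\end{gathered}
\end{equation}

\begin{lem}\label{grushin}
Suppose that $\mathcal P(\lambda)$ is injective for $\lambda$ in an open subset of $\{\re\lambda>0\}$. Then $(\bU(\lambda),\gamma(\lambda))=\mathcal P(\lambda)^{-1}(0,1)$ is holomorphic there. The eigenvalues of $\cL_{k,N}|_{\cH_X}$ in this set are the zeros of $\gamma$, with eigenvector $\bU(\lambda)$. A simple zero is an algebraically simple eigenvalue.
\end{lem}

\begin{proof}
Injectivity and index zero give invertibility. If $\bU$ is an eigenvector, then $\mathcal P(\lambda)(\bU,0)=(0,\alpha)$ with $\alpha\ne0$. Hence $\gamma(\lambda)=0$ and $\bU=\alpha\bU(\lambda)$. The converse is clear.

Differentiation gives $(\lambda-\cL_{k,N})\bU'+\bU=\gamma'\bF$. Suppose that $\gamma=0\ne\gamma'$ and that $\bU$ is in the range of $\lambda-\cL_{k,N}$. Then $\bF=(\lambda-\cL_{k,N})\mathbf W$ for some $\mathbf W$. After subtracting a multiple of $\bU$ from $\mathbf W$ we get $\mathcal P(\lambda)(\mathbf W,1)=0$, a contradiction.
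\end{proof}

\section{Representation of the dispersion function}\label{sec:4}

We now assume nondegeneracy and take $\lambda=\mu\sigma$ with $\sigma\in\cK$ and $\mu$ small. Constants $C$ depend on the pair, on $f$ and on $\cK$, but \emph{not on $k$ or $N$}. By the spectral theorem, $\lambda R$ and $DR=1-\lambda R$ are uniformly bounded, and $DR\to1-\Pi$ strongly on $L^2(\cC)$ as $\mu\to0$. Define
\[
T_\lambda\zeta=\zeta-DR(hG\zeta),\qquad\mathcal A_\lambda(\zeta,\gamma)=T_\lambda\zeta-\gamma DRf .
\]

\begin{lem}\label{planar}
As $\mu\to0$, the operators $\mathcal A_\lambda:(Z\cap\zeta_0^\perp)\times\C\to Z$ converge in norm to an isomorphism $\mathcal A_0$. Moreover $T_\lambda\zeta_0=-\lambda DR(h\chi)$.
\end{lem}

\begin{proof}
The map $\zeta\mapsto hG\zeta$ is compact. So the strong convergence of $DR$ gives convergence in norm to $\mathcal A_0(\zeta,\gamma)=T_0\zeta-\gamma(1-\Pi)f$. By \eqref{chi} and \eqref{f}, $\la(1-\Pi)f,\varphi_0\ra=1$. Thus $(1-\Pi)f$ is not in the range of $T_0$, and $\mathcal A_0$ is bijective. Finally $Dh=0$ and \eqref{chi} give $T_\lambda\zeta_0=\zeta_0-DR\zeta_0=\lambda R\zeta_0=-\lambda DR(h\chi)$.
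\end{proof}

Consider a solution of \eqref{bord} with $\alpha\in\{0,1\}$. As in \eqref{PV},
\begin{equation}\label{vort}
S\zeta+\dv(\Omega u)=SQ+u\cdot\nabla\Omega=\gamma Df .
\end{equation}
Hence $Q$ and $\zeta$ vanish outside $\cC$. Integrating \eqref{vort} gives $\lambda\int\zeta=0$, so $\zeta\in Z$. We put
\[
\tilde\zeta=\zeta-\alpha\zeta_0,\qquad\tilde p=p-\alpha p_0,\qquad\tilde u=u-\alpha u_0=J\nabla G\tilde\zeta+v .
\]
The last formula is the Helmholtz decomposition of $\tilde u$. Thus
\begin{equation}\label{v}
\curl v=0,\qquad\dv v=-S\rho,\qquad\|v\|\le\|\tilde u\|,\qquad\|\nabla G\tilde\zeta\|\le C\|\tilde\zeta\| .
\end{equation}
We also use the weighted norm $\|v\|_*=\|(1+|x|)^{-n_*/2}v\|$.

Although $\|R\|$ is of order $1/\mu$, the next lemma shows that this factor does not appear in the vorticity equation.

\begin{lem}[\bf Vorticity equation]\label{lem:vort}
We have
\begin{equation}\label{red}
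\mathcal A_\lambda(\tilde\zeta,\gamma)=\alpha\lambda DR(h\chi)+\mathsf r,\qquad\|\mathsf r\|\le C(\|\rho\|+\|v\|_*).
\end{equation}
\end{lem}

\begin{proof}
For $\varphi\in H^1_{\rm loc}$ we have $J\nabla\varphi\cdot\nabla\Omega=-D(h\varphi)$. Applying $R$ to \eqref{vort} and using Lemma \ref{planar}, we obtain the equation in \eqref{red} with $\mathsf r=\Omega\rho-R(v\cdot\nabla\Omega)$.

Take an open disc $B\supset\overline\cC$ and let $W=-\nabla G(\mathbf 1_B\rho)$. By \eqref{v}, the field $v+U\rho+\lambda W$ is divergence free in $B$. It therefore equals $J\nabla\varphi$ in $B$, with $\|\varphi\|_{H^1(B)}\le C(\|\rho\|+\|v\|_*)$. Since $U\cdot\nabla\Omega=0$,
\[
R(v\cdot\nabla\Omega)=-DR(h\varphi)-\lambda R(W\cdot\nabla\Omega),
\]
and the bound follows.
\end{proof}

\begin{lem}[\bf Impulse identity]\label{impulse}
We have
\begin{equation}\label{gamma}
\gamma=\lambda\la\chi,\tilde\zeta\ra+\lambda\la a,\rho\ra+\la p_0,\rho\ra .
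\end{equation}
\end{lem}

\begin{proof}
Pair \eqref{vort} with $\chi$. By \eqref{chi}, \eqref{f} and $\int\zeta=0$,
\[
\gamma=\lambda\la\chi,\tilde\zeta\ra+\la\varphi_0,\zeta\ra-\la\Omega\nabla\chi,u\ra .
\]
Now $\la\varphi_0,\zeta\ra=\la u_0,u\ra$, and \eqref{ident} gives
\[
\la u_0-\Omega\nabla\chi,u\ra=\la\nabla a,u\ra=\la a,S\rho\ra=\la\lambda a+p_0,\rho\ra .\qedhere
\]
\end{proof}

\section{Decoupling from the internal waves}\label{sec:5}

It remains to control the energy of the remainder,
\[
E^2=\|\tilde u\|^2+\|w\|^2+\|b\|^2 .
\]

\subsection{First step of decoupling}

The basic flow supplies energy only through the horizontal velocity, and only where its strain is appreciable. In that region the irrotational part $v$ is small.

\begin{lem}\label{hardy}
We have $\|v\|_*\le C(\|\rho\|+|\lambda|\,\|v\|)$.
\end{lem}

\begin{proof}
\emph{Case (T).} By \eqref{v}, $|\xi||\hat v|\le|\lambda||\hat\rho|+|\xi||\widehat{U\rho}|$, and $U$ is bounded. So the part of $v$ with frequencies $|\xi|\ge|\lambda|$ has $L^2$ norm at most $C\|\rho\|$. The remaining part has $L^\infty$ norm at most $C|\lambda|\|v\|$, and $(1+|x|)^{-3}$ is integrable.

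\emph{Case (R).} Here $D\rho=\dv(V\rho)-c\pa_\theta\rho$, with $V$ bounded. Write $v=-\nabla\Delta^{-1}\dv(V\rho)+\nabla g$. The first term has $L^2$ norm at most $C\|\rho\|$. In the second, $\nabla g\in L^2$ and $\Delta g=(c\pa_\theta-\lambda)\rho$. Since $\rho$ and $g$ are even, only even angular harmonics $n$ occur.

Let $q_n=(icn-\lambda)\rho_n$ and $A_\pm=g_n'\pm|n|g_n/r$. Then $(r^{1\mp|n|}A_\pm)'=r^{1\mp|n|}q_n$. As $A_\pm\in L^2(r\,dr)$, this implies
\[
A_-(r)=\int_0^r\Big(\frac sr\Big)^{|n|+1}sq_n(s)\frac{ds}s,\qquad A_+(r)=-\int_r^\infty\Big(\frac rs\Big)^{|n|-1}sq_n(s)\frac{ds}s\quad(|n|\ge2),
\]
while $A_+=A_-$ for $n=0$. Young's inequality in $L^2(dr/r)$ gives
\[
\|A_\pm/r\|_{L^2(rdr)}\le C(1+|n|)^{-1}\|q_n\|_{L^2(rdr)}\le C\|\rho_n\|_{L^2(rdr)} .
\]
Summing the squares over $n$ we get $\||x|^{-1}\nabla g\|\le C\|\rho\|$.
\end{proof}

\begin{prop}\label{apriori}
If $\mu$ is small, then for every $N>0$ each solution of \eqref{bord} with $\alpha\in\{0,1\}$ satisfies
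\begin{equation}\label{bounds}
E\le C\alpha,\qquad\|\rho\|+\|v\|_*+\|\mathsf r\|\le C\mu E,\qquad\|\tilde\zeta\|+|\gamma|+\|\tilde u\|_*\le C\mu\alpha .
\end{equation}
In particular $\mathcal P(\lambda)$ is injective. For $\alpha=1$ we also have
\begin{equation}\label{E2}
E^2\le C\mu+C|\la S^tp_0,b\ra| .
\end{equation}
\end{prop}

\begin{proof}
We have $\|\rho\|=\mu\|b\|\le\mu E$. So Lemmas \ref{hardy} and \ref{lem:vort} give the second bound in \eqref{bounds}. By Lemma \ref{planar}, \eqref{red} and \eqref{v},
\begin{equation}\label{pre}
\|\tilde\zeta\|+|\gamma|+\|\tilde u\|_*\le C\mu(\alpha+E).
\end{equation}
By \eqref{ident} and \eqref{bord},
\begin{equation}\label{tilde}
\lambda\tilde u+\cE\tilde u+\nabla\tilde p=\gamma F-\alpha\lambda u_0,\qquad Sw-Nb+ik\tilde p=-i\alpha kp_0,\qquad Sb+Nw=0,
\end{equation}
and $\dv\tilde u+ikw=0$. Take the real part of the scalar product of \eqref{tilde} with $(\tilde u,w,b)$. On the left, the terms containing $D$, $\varpi$, $N$ or $\tilde p$ cancel. On the right we substitute $kw=-\mu Sb$. This yields
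\[
E^2\re\lambda=\re\big[(\gamma F-\alpha\lambda u_0-\tilde u\cdot\nabla V,\tilde u)+i\alpha\mu(p_0,Sb)\big].
\]
By \eqref{decay}, the first scalar product is at most $C(|\gamma|+\alpha\mu+\|\tilde u\|_*)\|\tilde u\|_*$ in modulus. Since $\re\lambda\ge\mu/C$, we deduce from \eqref{pre} that
\[
E^2\le C\mu(\alpha+E)^2+C\alpha|\la S^tp_0,b\ra| .
\]
The last term is at most $C\alpha E$. For small $\mu$ this gives $E\le C\alpha$, and the other statements follow.
\end{proof}

\subsection{Second step of decoupling}

From now on $\alpha=1$. Limits are taken along arbitrary sequences of parameters $(k,N,\sigma)$ with $\sigma\in\cK$, so they are uniform in these parameters.

\begin{lem}\label{strong}
If $\mu\to0$ and $k\ge k_0$, then $E\to0$ and $\mu^{-2}\la p_0,\rho\ra\to\|p_0\|^2$.
\end{lem}

\begin{proof}
Note that $N\ge k_0/\mu\to\infty$. By \eqref{bord},
\begin{equation}\label{hydro}
b=N^{-1}Sw+i\mu p,\qquad\text{that is,}\qquad\mu^{-2}\rho=p-ik^{-1}Sw .
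\end{equation}
For a test field $\Xi$, the quantity $\la p,\dv\Xi\ra=\la\lambda u+\cE u-\gamma F,\Xi\ra$ is bounded by \eqref{bounds}. Hence $\la b,\dv\Xi\ra\to0$. Such divergences are dense in $L^2$ and $\|b\|\le C$, so $b\to0$ weakly. Since $S^tp_0\to-Dp_0$ in $L^2$, \eqref{E2} gives $E\to0$.

In case (T) let $\eta=1$. In case (R) let $\eta=\eta_0(\mu|x|)$, where $\eta_0$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By \eqref{decay}, $\|(1-\eta)p_0\|\le C\mu$ and $\|S^t(\eta p_0)\|\le C$. Thus \eqref{bounds} and \eqref{hydro} give
\[
\mu^{-2}\la p_0,\rho\ra=\la\eta p_0,p\ra+O(E+E/k_0)=\|p_0\|^2+\la\eta p_0,\tilde p\ra+o(1).
\]
Now $\eta p_0=\dv\Xi$ with $\Xi=\eta PX$. By \eqref{tilde} and \eqref{bounds},
\[
|\la\eta p_0,\tilde p\ra|\le C\mu+C\int(|\Xi|+|D\Xi|)\,|\tilde u|\,dx .
\]
In case (T) the integral is at most $CE$. In case (R), $|\Xi|+|D\Xi|\le C(1+|x|)^{-1}\mathbf 1_{|x|\le2/\mu}$. Using $\tilde u=J\nabla G\tilde\zeta+v$, the integral is then at most
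\[
C|\log\mu|^{1/2}\|\tilde\zeta\|+C\mu^{-1}\|v\|_*\le C\mu|\log\mu|^{1/2}+CE .
\]
In both cases it tends to zero.
\end{proof}

\begin{lem}\label{weak}
In case (T), fix $N>0$ such that $\pm iN$ are not eigenvalues of $D$. As $k\to0$,
\[
E\to0,\qquad k^{-2}\la p_0,\rho\ra-\la p_0,(S^2+N^2)^{-1}p_0\ra\to0 .
\]
\end{lem}

\begin{proof}
In this proof the constants may depend on $N$. By \eqref{bounds}, $\|\nabla\tilde u\|^2=\|\tilde\zeta\|^2+k^2\|w\|^2\le Ck^2$. As $U$ is bounded, \eqref{tilde} gives $\|\nabla\tilde p\|\le Ck$, and so $\|Dp\|\le C$. The scalar product of $ikp=Nb-Sw$ with $p$ then gives $k\|p\|^2\le C\|p\|+C$. Therefore
\[
\|p\|+\|\tilde p\|\le C/k,\qquad\|Sp\|\le C,\qquad\|D\tilde p\|\le Ck .
\]
Let $g=((S^t)^2+N^2)^{-1}p_0$. By the spectral theorem and the assumption on $N$, the operators $k(S^t\pm iN)^{-1}$ tend to zero strongly. Since $p_0,Dp_0\in L^2$, partial fractions give $\|g\|+\|Dg\|=o(1/k)$.

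By \eqref{bord}, $(S^2+N^2)b=ikNp$. Hence $\la S^tp_0,b\ra=ikN\la g,Sp\ra\to0$, and $E\to0$ by \eqref{E2}. Also $k^{-2}\la p_0,\rho\ra=\la g,p_0\ra+\la g,\tilde p\ra$. Finally, the equation for $g$ and $p_0=\dv(PX)$ give
\[
N^2\la g,\tilde p\ra=-\la PX,\nabla\tilde p\ra-\lambda^2\la g,\tilde p\ra-\la2\lambda g-Dg,D\tilde p\ra\to0 .\qedhere
\]
\end{proof}

\subsection{The dispersion relation and proof of the main results}

Proposition \ref{apriori}, applied to a compact neighbourhood of $\cK$, allows us to use Lemma \ref{grushin}. In the setting of either Lemma \ref{strong} or Lemma \ref{weak} we have $E\to0$, so $\|\mathsf r\|+\|\rho\|=o(\mu)$ by \eqref{bounds}. Divide \eqref{red} by $\lambda$. Lemma \ref{planar} and \eqref{zeta1} give
\[
\lambda^{-1}(\tilde\zeta,\gamma)\to\mathcal A_0^{-1}(1-\Pi)(h\chi)=(-\zeta_1,0).
\]
Inserting this in \eqref{gamma}, we obtain the dispersion relation
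\begin{equation}\label{disp}
\mu^{-2}\gamma(\mu\sigma)=\mu^{-2}\la p_0,\rho\ra-\fm\sigma^2+o(1),\qquad\text{uniformly for }\sigma\in\cK .
\end{equation}

\noindent{\sc Proof of Theorem \ref{main}.}
By \eqref{disp} and Lemma \ref{strong}, $\mu^{-2}\gamma(\mu\sigma)\to\|p_0\|^2-\fm\sigma^2$ locally uniformly in $\{\re\sigma>0\}$, and uniformly in $k\ge k_0$. If $\fm\le0$, the limit has no zero there, which proves (ii).

If $\fm>0$, the limit has the single simple zero $\sigma_*=\fm^{-1/2}\|p_0\|$. By Rouch\'e's theorem, $\gamma(\mu\sigma)$ has exactly one zero in a small disc centred at $\sigma_*$, and no other zero in $\cK$. This zero is simple and tends to $\sigma_*$. By Lemma \ref{grushin} it gives a simple eigenvalue, whose eigenvector is at $L^2$ distance $E\to0$ from $(u_0,0,0)$. The map $(u,w,b)\mapsto(\bar u,-\bar w,-\bar b)$ commutes with $\cL_{k,N}$, so the spectrum is symmetric about the real axis. By uniqueness the eigenvalue is real. \qed

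\medskip\noindent{\sc Proof of Theorem \ref{thm:Lamb}.}
Apply Theorem \ref{main} and Proposition \ref{examples}(a) to both summands of $\cH=\cH_{e_1}\oplus\cH_{e_2}$. \qed

\medskip\noindent{\sc Proof of Theorem \ref{fixedN}.}
We use the following classical facts on a finite measure $\nu$ on $\R$ and its Cauchy transform $C_\nu(z)=\int(z-s)^{-1}d\nu(s)$, see \cite{CMR,Lo}. For almost every real $N$ the principal value $C_\nu(N)$ exists and is the mean of the two nontangential limits of $C_\nu$ at $N$. The set where $|C_\nu(N)|>1$ has finite measure.

Our measure $\nu$ is even, because $p_0$ and $D$ are real. Hence, for almost every $N$,
\[
\la p_0,(S^2+N^2)^{-1}p_0\ra=\frac{C_\nu(N+i\lambda)+C_\nu(N-i\lambda)}{2N}\ \longrightarrow\ \frac{C_\nu(N)}N=\Theta(N).
\]
The eigenvalues of $D$ form a countable set. So for almost every $N$, Lemma \ref{weak} and \eqref{disp} give $\mu^{-2}\gamma(\mu\sigma)\to N^2\Theta(N)-\fm\sigma^2$, and we conclude as for Theorem \ref{main}. For the last statement, the measure $s^2\nu$ is finite since $Dp_0\in L^2$, and $N^2\Theta(N)=\|p_0\|^2+N^{-1}C_{s^2\nu}(N)$ almost everywhere. \qed

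\appendix
\section{Proof of Proposition \ref{examples}}\label{app}

\noindent{\bf The Lamb--Chaplygin dipole.}
Let $B$ be the unit disc. Here $c=1$, $\Omega=j^2\Psi\mathbf 1_B$ and $h=j^2\mathbf 1_B$ almost everywhere. Since $\psi=r^{-1}\sin\theta$ outside $B$, we have $\int x_2\Omega=2\pi$. Once nondegeneracy is known, \eqref{massT} gives $\fm=2\pi$ for $X=e_2$.

By \eqref{Lamb}, the streamlines in the upper half of $B$ are closed and symmetric in $x_1$. They shrink to the point $x_*=(0,r_*)$, where $J_1'(jr_*)=0$. Thus $T_0$ preserves parity in $x_1$, and $\Pi$ annihilates functions odd in $x_1$. For continuous $\varphi$, $\Pi\varphi(x)\to\varphi(x_*)$ as $x\to x_*$.

For real $\varphi$ with $\nabla\varphi\in L^2$ set
\[
q(\varphi)=\|\nabla\varphi\|^2-j^2\|\varphi\|^2_{L^2(B)},\qquad\mathfrak a(\varphi)=q(\varphi)+j^2\|\Pi\varphi\|_{L^2(B)}^2 .
\]
The form $\mathfrak a$ is unchanged by adding a constant to $\varphi$, and $\mathfrak a(G\zeta)=\la T_0\zeta,G\zeta\ra$. On the angular harmonic $n\ge1$, the eigenvalues of $-\Delta\varphi=\kappa^2\mathbf 1_B\varphi$ are found by matching $J_n(\kappa r)$ with $r^{-n}$. This gives $J_{n-1}(\kappa)=0$. The positive zeros $j_{n,l}$ of $J_n$ satisfy $j_{0,1}<j=j_{1,1}<j_{0,2}$, and $j_{n,1}$ increases with $n$ \cite{Wa}. Hence, for either angular factor $\cos n\theta$ or $\sin n\theta$:
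\begin{itemize}
\item for $n=1$, $q$ has one negative direction and no kernel;
\item for $n=2$, $q\ge0$, with equality only if $\varphi|_B$ has radial factor $J_2(jr)$;
\item for $n\ge3$, $q$ is positive.
\end{itemize}
For radial $\varphi$ with $\int_B\varphi=0$ we also have $q\ge0$, with equality only if $\varphi|_B$ is a multiple of $J_0(jr)$. This is because $j^2$ is the first positive radial Neumann eigenvalue of $B$.

\smallskip\emph{Direction $e_2$.} Let $T_0\zeta=0$ with $\zeta$ real, and let $\varphi=G\zeta$, a cosine series. If $\varphi$ is odd in $x_1$, then $n$ is odd and $-\Delta\varphi=j^2\mathbf 1_B\varphi$, so $\varphi=0$.

If $\varphi$ is even in $x_1$, then $n$ is even. Add a constant so that $\int_B\varphi=0$. Then $\mathfrak a(\varphi)=0$ forces $\Pi\varphi=0$ and $\varphi|_B\in\mathrm{span}\{J_0(jr),J_2(jr)\cos2\theta\}$. In particular $\varphi(x_*)=0$. This condition is nontrivial on the span, since $J_0(jr_*)=J_1(jr_*)/(jr_*)>0$. So the kernel has dimension one.

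\smallskip\emph{Direction $e_1$.} Now $\varphi$ is a sine series. For even $n$ we have $\mathfrak a=q\ge0$, with null space spanned by $\pa_1\psi$. We claim that $\mathfrak a$ is positive on series with odd $n$.

The function $\varphi_1=\Psi-x\cdot\nabla\Psi$ decays at infinity and satisfies
\[
(-\Delta-j^2\mathbf 1_B)\varphi_1=-2j^2\mathbf 1_B\Psi,\qquad\int_B\Psi\varphi_1=2\int_B\Psi^2 .
\]
Thus $q(\varphi_1)=-4j^2\int_B\Psi^2<0$. It follows that $q$ is positive on the $q$-orthogonal complement of $\varphi_1$, which is $\{\int_B\Psi\varphi=0\}$. Write $\varphi=t\varphi_1+\varphi'$ with $\varphi'$ in this complement. Since $\Pi\Psi=\Psi$, we have $\int_B\Psi\,\Pi\varphi=2t\int_B\Psi^2$, and therefore
\[
\mathfrak a(\varphi)=q(\varphi')+j^2\|\Pi\varphi-2t\Psi\|_{L^2(B)}^2 .
\]
If this vanishes, then $\varphi'=0$ and $t\Pi\varphi_1=2t\Psi$. But $\varphi_1(x_*)=\Psi(x_*)\ne0$, so $t=0$. This proves the claim and the nondegeneracy.

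Finally, pairing \eqref{zeta1} with $G\zeta_1$ and with $\chi=x_2$ gives
\[
\fm=-\mathfrak a(G\zeta_1)-j^2\|(1-\Pi)x_2\|_{L^2(B)}^2<0 .
\]

\medskip\noindent{\bf Existence of well separated pairs.}
Vortices with these profiles are constructed variationally in \cite{SVS}. We give a direct construction, which provides the convergence that we need. Let $\e=1/d$ and $x=\frac d2e_2+y$, with $y$ in the disc $B_2$ of radius $2$. Put
\[
\text{(T)}\quad\mathsf s=-1,\ \ \ell=y_2,\ \ \tau=-c;\qquad\qquad\text{(R)}\quad\mathsf s=1,\ \ \ell=y_2+\e|y|^2,\ \ \tau=\tfrac12cd,
\]
and
\[
K_\e\omega(y)=-\frac1{2\pi}\int_{B_2}\log|e_2+\e(y-\iota y')|\,\omega(y')\,dy' .
\]
We look for $\Phi\in C^1(\overline B_2)$, even in $y_1$ and close to $\Phi_0$, such that
\begin{equation}\label{IFT}
\Phi=G\omega+\mathsf sK_\e\omega+\tau\ell,\qquad\omega=\Phi_+^m .
\end{equation}
Given a solution, let $\Omega$ be $\omega$ on the upper core, extended by $\Omega\circ\iota=\mathsf s\Omega$. Then $\Psi-\Phi$ is constant on $B_2$, so $\nabla\Omega=h\nabla\Psi$ with $h=m\Phi_+^{m-1}$ there.

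At $\e=\tau=0$, equation \eqref{IFT} is solved by $\Phi_0$. Its linearization is the Fredholm operator $\varphi\mapsto\varphi-G(h_0\varphi)$ of index zero, where $h_0=m(\Phi_0)_+^{m-1}$. The radial profile $-\Phi_0'$ is a positive solution of the linearized equation on the harmonic $n=1$. By Sturm comparison, the only kernel elements with $n\ge1$ are the derivatives of $\Phi_0$. A radial kernel element is a multiple of $r\Phi_0'+\frac2{m-1}\Phi_0$. It vanishes at $r=1$, as does $G$ of any radial function supported in the unit disc. Since $\Phi_0'(1)\ne0$, it is zero.

Thus, on functions even in $y_1$, the kernel is spanned by $\pa_2\Phi_0$ and the range is annihilated by $\pa_2\omega_0$. The $\tau$-derivative $y_2$ is not in the range, because $\la y_2,\pa_2\omega_0\ra=-\int\omega_0\neq0$. The implicit function theorem gives solutions with $(\Phi,\tau)\to(\Phi_0,0)$ as $\e\to0$.

Let $\Gamma=\int\omega$. From $\la\omega,\pa_2\Phi\ra=\la\omega,\pa_2G\omega\ra=0$ and
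\begin{equation}\label{log}
\log|e_2+\e y|=\e y_2+\tfrac12\e^2(y_1^2-y_2^2)+O(\e^3)
\end{equation}
we get $\tau=\mathsf s\Gamma\e/2\pi+O(\e^2)$. By \eqref{steady}, $\nabla P\to|\nabla\Phi_0|^2y/|y|^2$ on $B_2$. So in case (R) the pressure is not a radial function of $x$.

\medskip\noindent{\bf Nondegeneracy and mass of well separated pairs.}
In both cases the elements of $Z$ are $\iota$-even. We identify them with their restrictions to the upper core, which have zero integral. Then $G$ becomes $G_\e=G+K_\e$, which tends to $G$ in norm on $L^2(B_2)$.

Since $\Phi\to\Phi_0$ in $C^1$, the streamline through any fixed $y$ with $0<|y|<1$ is closed for small $\e$ and tends to a circle in $C^1$. By dominated convergence and density, $h(1-\Pi)\to h_0(1-\Pi_0)$ strongly, where $\Pi_0$ is the circular mean. By compactness of $G$, $T_0$ converges in norm to $T^0=1-h_0(1-\Pi_0)G$. By the analysis above, $\ker T^0$ is spanned by $\pa_1\omega_0$ and $\pa_2\omega_0$, and the range of $T^0$ is annihilated by $\nabla\Phi_0$.

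Set
\[
\text{(T)}\quad y_*=y_1,\ \ \kappa=1,\ \ \beta=\Gamma\e^2/\pi;\qquad\qquad\text{(R)}\quad y_*=y_2,\ \ \kappa=d/2,\ \ \beta=2\Gamma\e^2/\pi,
\]
and $\pa_*=\pa/\pa y_*$. On $B_2$ we have $-\chi/\kappa=y_*+\text{const}+O(\e)$. Also $\zeta_0/\kappa$ tends, up to sign, to the derivative of $\omega_0$ in the other coordinate.

Integration by parts gives $K_\e\pa_*\omega=-\mathsf s\,\pa_*K_\e\omega$. So by \eqref{IFT}, $G_\e\pa_*\omega=\pa_*\Phi-2\mathsf s\,\pa_*K_\e\omega-\tau\pa_*\ell$. Since $\Pi\pa_*\Phi=0$, we obtain from \eqref{log}
\begin{equation}\label{small}
T_0\pa_*\omega=h(1-\Pi)\big(2\mathsf s\,\pa_*K_\e\omega+\tau\pa_*\ell\big)=\beta\,h(1-\Pi)\big(y_*+O(\e)\big).
\end{equation}

Consider, along any sequence $\e\to0$, real solutions $(\zeta,\delta)\in Z\times\R$ of
\begin{equation}\label{test}
T_0\zeta=-\delta\kappa^{-1}h(1-\Pi)\chi,\qquad\la\zeta,\zeta_0\ra=0,\qquad\|\zeta\|+|\delta|=1 .
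\end{equation}
By compactness a subsequence converges strongly, and its limit satisfies $T^0\zeta^0=\delta^0h_0y_*$. Pairing with $\pa_*\Phi_0$ gives $\delta^0=0$. Therefore $\zeta^0=t\pa_*\omega_0$ with $t\ne0$. Now pair \eqref{test} with $G_\e\pa_*\omega$. By the symmetry of $T_0$ and \eqref{small},
\[
\beta\big(-t\Gamma+o(1)\big)=\delta\big(-\Gamma+o(1)\big),
\]
so that $\delta/\beta\to t$.

In particular \eqref{test} has no solution with $\delta=0$ when $\e$ is small. This is the nondegeneracy. Taking $(\zeta,\delta)$ proportional to $(\zeta_1,\kappa)$ and counting both cores, we find
\[
\fm=\frac{2\kappa}\delta\int_{B_2}\chi\zeta\,dy=\frac{2\kappa^2\Gamma}\beta\,(1+o(1)).
\]
This is $2\pi d^2(1+o(1))$ in case (T) and $\frac\pi4d^4(1+o(1))$ in case (R). \qed

\end{document}
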